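# Classification of tall Hamiltonian manifolds of complexity one

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $K$ be a connected compact Lie group, not necessarily abelian. We classify the compact Hamiltonian $K$-manifolds all of whose symplectic reductions are surfaces. The invariants are the momentum polytope, the principal isotropy group, the position of the exceptional orbits over a surface $\Sigma$, the Duistermaat–Heckman function, and a finite invariant governed by $H^1(\Sigma,\pi_0(Z))$. Here $Z$ is a compact abelian group which is read off from a root system. We also determine exactly which invariants occur.

## 1. Introduction

Let a connected compact Lie group $K$ act on a compact connected symplectic manifold $M$ in a Hamiltonian fashion. The complexity of $M$ is half the dimension of a generic symplectic reduction. Complexity zero is understood. After Delzant's work on tori [De], Knop [Kn2], using a theorem of Losev [Lo], classified these *multiplicity free* manifolds for every $K$ by their momentum polytope $P$ and a lattice $\Lambda$ which encodes the principal isotropy group.

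A manifold of complexity one is called *tall* if none of its reductions is a point, so that all of them are surfaces. Karshon [Ka] classified circle actions in dimension four. Karshon and Tolman [KT1], [KT2], [KT3] then classified tall torus actions in all dimensions; see [Li] for recent work on tori. For non-abelian groups, the only classification known to us is Chiang's [Ch], for $SU(2)$ and $SO(3)$ in dimension six. The algebraic counterpart of the problem is studied in [Ti]. In this paper we classify tall manifolds for every $K$ and in every dimension.

We first describe the invariants. Precise definitions follow in sections 2 to 4.

1. *The pair $(P,\Lambda)$.* It is also the pair of a multiplicity free manifold $F$, and $M$ behaves like a singular bundle with fiber $F$ over a closed oriented surface $\Sigma$. The root system of $F$ determines closed subgroups $Z\subseteq Z_\xi$, $\xi\in P$, of the torus with character group $\Lambda$.

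2. *The painting.* The orbit space $M/K$ is homeomorphic to $P\times\Sigma$. Outside a closed set $E\subseteq P\times\Sigma$ of exceptional orbits, $M$ is locally isomorphic to $F\times\Sigma$. Each $x\in E$ is labelled by its local model. If $x$ lies over $\xi$, the label determines a convex piecewise linear function $\nu_x$ and a monodromy $m_x\in Z_\xi$.

3. *The area function* $a$, which gives the symplectic area of the reductions. It is equivalent to the Duistermaat–Heckman measure.

Let $E_\xi$ be the finite set of points of $E$ over $\xi$. A function $a:P\to\mathbb R_{>0}$ is *admissible* for $E$ if for every $\xi\in P$ there is $\gamma\in\operatorname{Lie}Z_\xi$ such that

$$
\exp\gamma=\prod_{x\in E_\xi}m_x\qquad\text{and}\qquad a(\xi+\lambda)=a(\xi)+\langle\lambda,\gamma\rangle-\sum_{x\in E_\xi}\nu_x(\lambda)\tag{1.1}
$$

for all small $\lambda$ with $\xi+\lambda\in P$. A *marking* of $M$ by $E$ is an isotopy class of isomorphisms from the labelled orbit space $M/K$ to $(P\times\Sigma,E)$. Our main result is:

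**1.1. Theorem.** *Let $K$ be a connected compact Lie group.*

*i) Let $M$ be a compact tall Hamiltonian $K$-manifold. Then $(P,\Lambda)$ is the pair of a multiplicity free manifold, $M/K$ is isomorphic to a painting, and the area function is admissible.*

*ii) Conversely, let $(P,\Lambda)$ be the pair of a compact multiplicity free manifold, $E\subseteq P\times\Sigma$ a painting, and $a$ an admissible function. Then there is a compact tall manifold with these invariants. The isomorphism classes of such manifolds, marked by $E$, form a principal homogeneous space for the finite group $H^1(\Sigma,\pi_0(Z))$.*

Forgetting the marking means dividing this finite set by the automorphisms of the painting. In particular:

**1.2. Corollary.** *If $\Sigma$ is a sphere or $Z$ is connected, then $M$ is determined up to isomorphism by $(P,\Lambda)$, its painting, and its area function.*

For a torus, $Z$ is connected, and we obtain a new proof of the classification of Karshon and Tolman for compact manifolds. Two features are absent for tori: the finite invariant, and the requirement in (1.1) that $\gamma$ lie in $\operatorname{Lie}Z_\xi$. Both are illustrated at the end of the paper.

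The proof rests on the observation that each local model of a tall manifold becomes multiplicity free after adding a circle to $K$. Knop's results therefore control the local models, and we never have to list them. In section 5 we compute the sheaf of orbit preserving automorphisms. In section 6 we show that a homeomorphism of labelled orbit spaces can be deformed until it lifts locally. In section 7 we compute the obstruction to a global lift. Existence is proved in section 8.

Several ideas are borrowed. Paintings, the maps which we call $\mu$-maps, and the use of Moser's method are due to Karshon and Tolman in the abelian case. So is the treatment of the lifting problem by sheaf cohomology, which they adapted from [HS]. The resolution in section 7 is modelled on [Kn2], §10. The patching argument in section 6 is the one used for Gromov's flexible sheaves [Gr].

We do not classify the complexity one manifolds having a reduction which is a point. However, Theorem 1.1 is proved for all convex manifolds, compact or not. It therefore applies to the tall part of any compact manifold of complexity one, which is open and dense (Proposition 8.3).

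**Notation:** We identify $\mathfrak k$ with $\mathfrak k^*$ by an invariant scalar product, and we fix a Weyl chamber $\mathfrak t^+$ with Weyl group $W$. The moment map is $\mu$, and $\psi(x)$ is the point of $\mathfrak t^+$ conjugate to $\mu(x)$. The Hamiltonian vector field $v$ of a function $g$ satisfies $\iota_v\omega=-dg$. A character $\lambda$ of a torus is regarded as a linear form, through $\exp\gamma\mapsto e^{2\pi i\langle\lambda,\gamma\rangle}$. Isomorphisms of Hamiltonian manifolds are equivariant symplectomorphisms which preserve $\mu$.

## 2. The multiplicity free case

A connected Hamiltonian $K$-manifold $M$ is *convex* if $P=\psi(M)$ is convex and $\psi:M\to P$ is proper and open with connected fibers. Then $P$ is locally polyhedral. If $\mu$ is proper then $M$ is convex ([Sj], [Kn1]). If $U\subseteq P$ is open and convex, then $M_U:=\psi^{-1}(U)$ is convex too. We put $Q=M/K$ and write $Q_\xi$ for the fiber over $\xi$, which is the reduction at $\xi$. The complexity $c$ is given by $\dim Q=\dim P+2c$. From now on, *tall manifolds are assumed to be convex but need not be compact.*

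Let $P^0$ be the relative interior of $P$, and $L$ its centralizer. Then $N=\mu^{-1}(P^0)$ is a symplectic $L$-manifold and $M_{P^0}=K\times^LN$ is dense in $M$. If $L_0$ is the kernel of the action on $N$, then $A=L/L_0$ is a torus [LMTW]. Its character group $\Lambda$ is a lattice in the vector space parallel to $P$.

The torus $A$ acts on $M_{P^0}$, commuting with $K$ and preserving $\omega$, $\mu$ and every $K$-orbit. For $x\in Q$, let $Z_x\subseteq A$ be the group of elements whose action extends to a diffeomorphism of an invariant neighborhood of the orbit $x$.

We need the following results of Knop. They are Theorem 10.2, Theorem 11.2, and the combination of Lemma 4.5, Theorems 9.1 and 9.2 and Proposition 9.4 in [Kn2].

**2.1. Theorem.** *i) A convex multiplicity free manifold $F$ is determined up to isomorphism by $(P,\Lambda)$, and $F/K=P$.*

*ii) Let $P\subseteq\mathfrak t^+$ be convex and locally polyhedral. Then $(P,\Lambda)$ comes from such a manifold if and only if it does so near every point of $P$.*

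*iii) There is a root system $\Phi\subseteq\Lambda$, whose Weyl group acts on the affine span of $P$ through elements of $W$, with the following property. For each simple root $\alpha$, the set $P_\alpha$ of points of $P$ fixed by the reflection $s_\alpha$ is non-empty, and for $\xi\in F/K$,*

$$
Z_\xi=\bigcap_{\alpha\,:\ \xi\in P_\alpha}\ker\alpha .
$$

We call $(P,\Lambda)$ a *multiplicity free pair*. Put $Z_U=\bigcap_{\xi\in U}Z_\xi$ and $Z=Z_P$. Thus $\pi_0(Z)$ is dual to the torsion subgroup of $\Lambda/\mathbb Z\Phi$. Simple roots are linearly independent, so for $U'\subseteq U$ the quotient $Z_{U'}/Z_U$ is a torus. Hence

$$
\pi_0(Z_U)\to\pi_0(Z_{U'})\quad\text{is surjective.}\tag{2.1}
$$

Next we recall the local normal form (see [GS]). Let $\mu(x)=\xi\in\mathfrak t^+$, let $H=K_x$, and let $S$ be the symplectic slice with a compatible unitary structure. The *type* of the orbit is the $K_\xi$-conjugacy class of $(H,S)$. By the cross-section theorem, $M$ is induced over a neighborhood of $\xi$ from a Hamiltonian $K_\xi$-manifold, and so are all equivariant maps which preserve $\mu$. *In local arguments we therefore replace $K$ by $K_\xi$ and shift $\xi$ to $0$.* Then a neighborhood of the orbit is isomorphic to a neighborhood of the zero section $K/H$ in the *model*

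$$
Y=K\times^H(\mathfrak h^\perp\oplus S),\qquad \mu[k,u,s]=k(u+\mu_S(s)).
$$

This is the symplectic quotient of $T^*K\times S$ by $H$. The maps $\delta_t[k,u,s]=[k,t^2u,ts]$ multiply both $\omega$ and $\mu$ by $t^2$.

**2.2. Definition.** A *$\mu$-map* is an equivariant, orientation preserving diffeomorphism between invariant open subsets of Hamiltonian manifolds which preserves $\mu$.

## 3. The local models

A model $Y$ is *tall* if it has complexity one and $\mathbb C[S]^H\ne\mathbb C$. By the Kempf–Ness theorem, the reduction of $Y$ at $0$ is $\operatorname{Spec}\mathbb C[S]^H$. Since reductions are connected, all models of a tall manifold are tall.

Fix a tall model with momentum cone $C=\psi(Y)$ and reductions $Y_\lambda$. The scalars on $S$ define a circle action on $Y$ which commutes with $K$. Its Hamiltonian is $r=\pi|s|^2$.

**3.1. Lemma.** *i) $Y$ is a convex multiplicity free $K\times S^1$-manifold. Its momentum image $\tilde C$ is the region above the graph of a convex piecewise linear function on $C$.*

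*ii) $\mathbb C[S]^H=\mathbb C[f]$ with $f$ homogeneous, and $(\psi,f):Y/K\to C\times\mathbb C$ is a homeomorphism.*

*Proof:* The map $(\mu,r)$ is proper. So $Y$ is convex for $K\times S^1$, and $\tilde C$ is a polyhedral cone in $C\times\mathbb R_{\ge0}$. It projects onto $C$, and it contains $\{0\}\times\mathbb R_{\ge0}$ because $\mu_S^{-1}(0)\neq\{0\}$. Hence $\tilde C$ has the stated shape and dimension $\dim C+1$. The circle acts non-trivially on $Y/K$, because it acts non-trivially on $\mathbb C[S]^H$. Therefore $\dim Y/(K\times S^1)=\dim C+1$. This proves i).

The space $Y_\lambda$ is the Kähler quotient by $H$ of the product of $S$ with the opposite of the coadjoint orbit $K\lambda$. By [HL], it is a normal complex space on which the elements of $\mathbb C[S]^H$ are holomorphic. By i), $Y_\lambda/S^1$ is a half-line. So $Y_\lambda$ is a connected non-compact Riemann surface. For $\lambda=0$ this shows that $\mathbb C[S]^H$ is a positively graded normal domain of dimension one. Hence it equals $\mathbb C[f]$.

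The only common zero of $\mu_S$ and $f$ is $0$, so $(\mu,f)$ is proper on $Y$. Thus $f:Y_\lambda\to\mathbb C$ is a finite branched covering. Let $c\ne0$. The Poisson bracket $\{\operatorname{Re}f,\operatorname{Im}f\}$ can be computed on $S$, where it is a non-zero multiple of $|df|^2$. So $f^{-1}(c)\subseteq Y$ is a symplectic submanifold. It is connected: a fiber of $f:S\to\mathbb C$ contains a unique closed $H^{\mathbb C}$-orbit, so $H$ permutes its components transitively. Its moment map is proper, so its reductions are connected. Therefore $f:Y_\lambda\to\mathbb C$ has degree one. Now $(\psi,f)$ is a proper continuous bijection. ∎

Put $d=\deg f$ and $\rho=r/d$. The flow of $\rho$ multiplies $f$ by $e^{2\pi it}$. We define

$$
\nu(\lambda)=\min_{Y_\lambda}\rho,\qquad m=\text{the time one map of the flow of }\rho .
$$

The function $\nu$ is convex and piecewise linear. The map $m$ preserves each $K$-orbit, and $m^d=1$. Since $\rho$ generates an effective circle action on $Y_\lambda$, we have for generic $\lambda$ and $\epsilon>\nu(\lambda)$

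$$
\operatorname{area}\big(Y_\lambda\cap\{\rho\le\epsilon\}\big)=\epsilon-\nu(\lambda).\tag{3.1}
$$

Let $H^0$ be the identity component of $H$. We decompose

$$
S=S_0\oplus S_1,\qquad S_0=S^{H^0},\quad S_1=\mathfrak hS .
$$

Since $\mathbb C[S]^{H^0}$ is finite over $\mathbb C[f]$, we have $\dim_{\mathbb R}S_0\le2$.

An orbit is *ordinary* if $S^H\ne0$, and *exceptional* otherwise. In the ordinary case $Y=Y'\times\mathbb C$, where $Y'$ is a multiplicity free model with the same cone and lattice. In particular, the ordinary orbits form an open set.

**3.2. Lemma.** *Every orbit of $Y$ with $f\ne0$ is ordinary. In a local product decomposition $Y'\times D$ at such an orbit, with $D$ a disc, $(y,w)\mapsto(y,f(y,w))$ is locally a $\mu$-map to $Y'\times\mathbb C$. The exceptional orbits correspond to $E_Y\times\{0\}$, where $E_Y\subseteq C$ is a closed cone, not necessarily convex.*

*Proof:* The Hamiltonian vector fields of $\operatorname{Re}f$ and $\operatorname{Im}f$ are invariant and tangent to the fibers of $\mu$. Where $f\ne0$, they span a symplectic plane on which $df$ is an orientation preserving isomorphism. This plane is a trivial summand of the slice, so the orbit is ordinary. The slices of $Y'$ have no trivial summand. Hence, modulo the tangent space of the orbit, the plane is the tangent plane of $D$. This gives the second claim. The set $E_Y$ is a cone because $\delta_t$ preserves isotropy groups and slice representations. ∎

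## 4. The orbit space

Let $M$ be tall. By Lemmas 3.1 and 3.2, each $Q_\xi$ is a closed oriented surface with finitely many exceptional points. So there are ordinary orbits over every $\xi$, and Theorem 2.1 shows that $(P,\Lambda)$ is a multiplicity free pair. Let $F$ be the corresponding manifold. Near an ordinary orbit, $M$ is isomorphic to $F_U\times D$.

**4.1. Definition.** Let $(P,\Lambda)$ be a multiplicity free pair. A *type over $\xi\in P$* is the class of a pair $(H,S)$ for $K_\xi$ whose model is tall, has lattice $\Lambda$, and has the tangent cone of $P$ at $\xi$ as its momentum cone.

Let $\Sigma$ be a closed connected oriented surface. A *painting* is a closed set $E\subseteq P\times\Sigma$ in which every $x\in E_\xi$ is labelled by an exceptional type over $\xi$, subject to the following condition. If $Y$ is the model of $x$, then a neighborhood of $x$ in $E$ projects homeomorphically, and preserving labels, onto a neighborhood of $\xi$ in $\xi+E_Y$. We write $\nu_x,m_x$ for the data $\nu,m$ of $Y$.

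An *isomorphism* between paintings or orbit spaces is a homeomorphism over $P$ which preserves the orientation of the fibers and matches the exceptional points together with their types.

**4.2. Definition.** An isomorphism of orbit spaces is *smooth* if it is locally induced by $\mu$-maps. A family $h_b$ of isomorphisms is *smooth* if, locally in the point and in $b$, it is induced by a smooth family of $\mu$-maps.

**4.3. Lemma.** *Let $x_1,\dots,x_k$ be the exceptional points of $\Sigma:=Q_\xi$, with models $Y_i$ and invariants $f_i$. There are a smooth structure on $\Sigma$, a convex open neighborhood $U$ of $\xi$, and a homeomorphism $(\psi,q):Q_U\to U\times\Sigma$ such that:*

*i) Over a coordinate disc $D_i$ around $x_i$, the manifold $M_U$ is identified with an open subset of $Y_i$, and $q=f_i$.*

*ii) Outside the sets $U\times\{x_i\}$, the map $(\psi,q)$ is locally induced by $\mu$-maps to $F_U\times\Sigma$.*

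*Proof:* Cover $Q_\xi$ by the charts $Y_i$ and by product charts $F_U\times D$. By Lemma 3.2, the functions $f_i$ and the coordinates on the discs $D$ form a smooth atlas of $\Sigma$. They also define smooth invariant maps from the charts to $\Sigma$, each inducing the identity of $Q_\xi$.

Embed $\Sigma$ in some $\mathbb R^l$. Average these maps by an invariant partition of unity, using only $f_i$ near $x_i$, and retract to $\Sigma$ along a tubular neighborhood. This gives $q$. Near $Q_\xi$, the map $(\psi,q)$ is a local homeomorphism satisfying i) and ii), and it is injective on $Q_\xi$. Since $\psi$ is proper, the lemma holds for small $U$. ∎

Thus $Q\to P$ is a fiber bundle. It is trivial because $P$ is contractible. So $Q$ is isomorphic to a painting.

**4.4. Lemma.** *Two paintings of the same genus with the same types over $\xi$, counted with multiplicity, are isomorphic over a neighborhood of $\xi$.*

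*Proof:* Near $\xi$, a painting is a disjoint union of graphs of continuous maps $e_i:\xi+E_{Y_i}\to\Sigma$. Extend the $e_i$ to a neighborhood of $\xi$ by Tietze's theorem. Fiberwise translations, cut off near the points $e_i(\xi)$, make them constant. Now apply a homeomorphism of surfaces which matches these points. ∎

**Remark:** For compact $P$, isomorphism classes of paintings are homotopy classes, as in [KT2]. Regard a painting as a labelled space $E$ over $P$ with a map $e:E\to\Sigma$ which is injective on each fiber. An isomorphism $(h_\eta)_{\eta\in P}$ yields the homotopy $h_{\xi+t(\eta-\xi)}\circ e$ through such maps, starting at $h_\xi\circ e$. Conversely, if $e'$ is close to $e$, write $e'=\exp v$ for a metric on $\Sigma$. Extend $v$ to a continuous family of $C^1$-small vector fields $v_\eta$ on $\Sigma$, using Tietze's theorem and a partition of unity. Then $w\mapsto\exp v_\eta(w)$ is an isomorphism from $e$ to $e'$.

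Finally, for a regular value $\eta\in P^0$ of $\mu|_N$, let $a(\eta)$ be the symplectic area of the orbifold $Q_\eta$. We will see that $a$ extends continuously to $P$.

## 5. Automorphisms

Let $Y,Y'$ be tall models. A $\mu$-map $Y\to Y'$ is *linear* if it has the form

$$
[k,u,s]\mapsto[kn^{-1},nu,gs],\tag{5.1}
$$

where $nHn^{-1}=H'$ and $g:S\to S'$ is a real linear isomorphism intertwining the two actions. It is *unitary* if $g$ is. The unitary automorphisms of $Y$ form a compact Lie group. Each of them multiplies $f$ by a scalar of modulus one, so it acts on $C\times\mathbb C$ by a rotation.

**5.1. Lemma.** *Let $\varphi$ be a germ of a $\mu$-map $Y\to Y'$ which maps the zero section to the zero section.*

*i) The family $\varphi_t=\delta_t^{-1}\varphi\delta_t$ extends smoothly to $t=0$, and $\varphi_0$ is linear.*

*ii) Let $|g|=(g^*g)^{1/2}$, formed with the Euclidean structures. Replacing $g$ by $g|g|^{-\tau}$, $0\le\tau\le1$, joins $\varphi_0$ to a unitary map through linear $\mu$-maps.*

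*Both deformations depend smoothly on parameters. In particular, $\mu$-maps preserve types.*

*Proof:* i) The projection and $\mu$ embed $Y'$ as a closed submanifold of $(K\times^{H'}S')\times\mathfrak k^*$. The second component of $\varphi_t$ is $\mu$. The first is obtained from that of $\varphi\delta_t$ by fiberwise division by $t$. Since $\varphi\delta_0$ has values in the zero section, it is smooth at $t=0$. Its limit is $[kn^{-1},gs]$, where $g$ is the map induced by $d\varphi$ on $S=\ker d\mu/T(K/H)$. So $g$ is invertible. Comparing moment maps gives (5.1) and $\mu_{S'}(gs)=n\mu_S(s)$.

ii) Polarizing the last equation gives $\omega(g\zeta s,gs')=\omega(\zeta s,s')$ for $\zeta\in\mathfrak h$. So $g:S_1\to S_1'$ is symplectic. Since $\varphi_0$ preserves the orientation, so does $g:S_0\to S_0'$. The operators $|g|^\tau$ commute with $H$ and are symplectic on $S_1$, hence they preserve $\mu_S$. The map $g|g|^{-1}$ is orthogonal. It is symplectic on $S_1$, and also on $S_0$ because $\dim_{\mathbb R}S_0\le2$. So it is unitary. ∎

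Let $M$ be tall. We consider four sheaves on $Q$:

- $\mathcal A$, the $\mu$-maps which preserve every orbit;
- $\mathcal V$, the invariant vector fields which are tangent to the orbits and annihilate $\mu$;
- $\mathcal Z$, the subsheaf of the constant sheaf $A$ with stalks $Z_x$;
- $\mathfrak z$, the subsheaf of the constant sheaf $\operatorname{Lie}A$ with stalks $\operatorname{Lie}Z_x$.

The sheaf $\mathcal V$ is a module over the smooth invariant functions, so it is fine.

Let $Q^0$ be the set of ordinary orbits over $P^0$. The torus $A$ acts freely there, as it does on $F_{P^0}$ ([Kn2], Lemma 2.3). On $Q^0$, sections of $\mathcal A$ and $\mathcal V$ are given by functions with values in $A$ and $\operatorname{Lie}A$, respectively. By section 3, $Q^0$ is dense, and every point of $Q$ has arbitrarily small neighborhoods which meet $Q^0$ in a connected set. In particular, $\mathcal A$ is abelian, and the time one flow is a homomorphism $\exp:\mathcal V\to\mathcal A$.

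**5.2. Proposition.** *Let $x\in Q$ lie over $\xi$, with model $Y$.*

*i) $Z_x$ is the group of unitary automorphisms of $Y$ which preserve every orbit. In particular $m_x\in Z_x$.*

*ii) $Z_x$ equals the group $Z_\xi$ of $F$.*

*iii) The maps $\gamma\mapsto(\gamma,\exp(-\gamma))$ and $(v,z)\mapsto z\exp v$ form an exact sequence*

$$
0\to\mathfrak z\to\mathcal V\oplus\mathcal Z\to\mathcal A\to0 .
$$

*Proof:* i) Let $G$ be the group in question. It is a compact abelian Lie group whose elements are $A$-valued functions on the connected set $Q^0$ of the model. Those of finite order are constant, and they are dense in $G$. So $G\subseteq Z_x$.

If $\varphi\in\mathcal A_x$, then $\varphi_0$ preserves every orbit and hence the function $r$. Thus $|g|=1$ and $\varphi_0\in G$. An element $\varphi\in Z_x$ commutes with $\delta_t$, so $\varphi=\varphi_0\in G$.

ii) This is clear if $x$ is ordinary. In general, $Z_x\subseteq Z_\xi$ because there are ordinary points of $Q_\xi$ arbitrarily close to $x$.

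For the converse, apply Theorem 2.1 iii) to the $K\times S^1$-manifold $Y$, whose torus contains $A$. The Weyl group of $K\times S^1$ fixes the ray $\{0\}\times\mathbb R_{\ge0}\subseteq\tilde C$ pointwise. So an element of the torus acts smoothly near the vertex as soon as it does so near the $K\times S^1$-orbit over some $(0,r)$ with $r>0$. That orbit consists of ordinary $K$-orbits over $\xi$, near which $Z_\xi$ acts smoothly.

iii) Let $\varphi\in\mathcal A_x$. The smooth path $\varphi_t$ lies in $\mathcal A_x$ and is generated by vector fields $v_t\in\mathcal V_x$. On $Q^0$, and hence everywhere,

$$
\varphi=\varphi_0\exp\Big(\int_0^1v_t\,dt\Big).
$$

Since $\varphi_0\in Z_x$, this proves surjectivity. If $z\exp v=1$, then $v$ is a constant $\gamma$ on $Q^0$ near $x$. Its flow is smooth, so $\gamma\in\operatorname{Lie}Z_x$. ∎

**Remark:** Let $(l,t)\in L\times\mathbb R$ act on the cross-section of $Y$ through $l$ and the time $t$ flow of $\rho$. If it acts trivially then it fixes $f$, so $t\in\mathbb Z$. Hence the kernel of this action is

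$$
\{(l,t)\mid t\in\mathbb Z,\ \ l\,m^t=1\text{ in }A\}.\tag{5.2}
$$

By Theorem 2.1 i), a type over $\xi$ is therefore determined by the combinatorial data $(d,\nu,m)$. By Lemma 3.1 and [Kn2], §3, the types come from smooth affine spherical varieties for $K_\xi^{\mathbb C}\times\mathbb C^\times$, which are classified in [KVS].

## 6. Smoothing

Let $M,M'$ be tall manifolds with the same pair $(P,\Lambda)$, and let $Q,Q'$ be their orbit spaces.

**6.1. Theorem.** *Every isomorphism $Q\to Q'$ is isotopic to a smooth one. Two smooth isomorphisms which are isotopic can be joined by a smooth family.*

We prove this with parameters. Let $B=[0,1]^j$, $j\ge0$, and let $X\subseteq P$ be closed. Let $h_b$, $b\in B$, be a continuous family of isomorphisms over a neighborhood of $X$ which is smooth for $b$ near $\partial B$. A *smoothing near $X$* is a homotopy of such families over a smaller neighborhood of $X$ which is stationary near $\partial B$, starts at $h$, and ends at a smooth family.

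**6.2. Lemma.** *Smoothings exist near every point $\xi\in P$.*

*Proof:* Apply Lemma 4.3 to $Q$ and $Q'$, with the same model and the same $f$ for points of the same type. An isomorphism over $U$ is then a family of homeomorphisms $h_\eta:\Sigma\to\Sigma'$, $\eta\in U$.

Let $\Gamma$ be the space of orientation preserving diffeomorphisms $\Sigma\to\Sigma'$ which match the marked points and their types, and which are rotations near the marked points. We regard its elements as families independent of $\eta$. They are smooth isomorphisms, since the flow of $\rho$ lifts the rotations.

*Step 1. A smooth family with compact parameter space can be deformed smoothly into $\Gamma$, after shrinking $U$.*

Near $x_i$, lift $h_b$, locally in $b$, to $\mu$-maps $\varphi_b$ of $Y_i$. Lemma 5.1 gives a smooth path from $\varphi_b$ to a unitary map. Any other lift is $\theta\varphi_b$ with $\theta\in\mathcal A$. The linear part $\theta_0$ is unitary and preserves every orbit, so $|g|$ is unchanged and both lifts induce the same path on orbit spaces. We obtain a smooth isotopy $\kappa_{b,t}h_b$ of the germ of $h_b$ at $x_i$, with $\kappa_{b,0}=\mathrm{id}$, which ends in a rotation.

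This isotopy extends to all of $Q_U$. Indeed, local lifts of $\kappa_{b,t}$ are generated by invariant vector fields tangent to the fibers of $\mu$, and any two of these differ by a section of $\mathcal V$. Patch them by a partition of unity in $b$, cut them off by an invariant bump function, and integrate. The resulting flow consists of $\mu$-maps and induces $\kappa_{b,t}$ near the marked point.

So we may assume that $h_b$ is a rotation, independent of $\eta$, on $U\times D_i$, for smaller $U$ and $D_i$. By Lemma 4.3 ii), away from the marked points $h_b$ is given by a smooth $K$-invariant map

$$
g_b:F_U\times(\Sigma\setminus\{x_1,\dots,x_k\})\to\Sigma'.
$$

For small convex $U$, the manifold $F_U$ is the part of a model lying over $U$, so it is stable under $\delta_t$ for $0\le t\le1$. Then $g_b(\delta_ty,w)$ is a smooth deformation. It leaves the rotations unchanged, and for $t=0$ it lies in $\Gamma$.

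*Step 2.* Choose a compact submanifold with boundary $B_0$ in the interior of $B$ such that $h$ is smooth near $B\setminus\operatorname{int}B_0$. Apply Step 1 on a collar of $\partial B_0$ and cut off the deformation. We may then assume that $h_b$ is a smooth family in $\Gamma$ for $b$ near $\partial B_0$.

For $\eta\in\xi+E_{Y_i}$, the point $h_{b,\eta}(x_i)$ is a marked point. By continuity it equals $h_{b,\xi}(x_i)$, which has the same model as $x_i$. Since the $E_{Y_i}$ are cones, $h_{b,\xi+t(\eta-\xi)}$ is a homotopy through isomorphisms. It fixes the families in $\Gamma$, and it makes $h_b$ independent of $\eta$ for $b\in B_0$.

We are left with a family of homeomorphisms of marked surfaces which lies in $\Gamma$ near $\partial B_0$. For a closed surface with finitely many marked points, the inclusion of the diffeomorphisms into the homeomorphisms is a weak homotopy equivalence (see [Sm], [EE], [ES], [Ha]). Requiring rotations near the marked points does not change the homotopy type, since $GL_2^+(\mathbb R)$ retracts to $SO(2)$. So the family can be deformed, relative to a neighborhood of $\partial B_0$, to a smooth family in $\Gamma$. ∎

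*Proof of Theorem 6.1:* Call a function on $P$ smooth if it comes from a smooth invariant function on a neighborhood of $KP$ in $\mathfrak k^*$. Such a function may be substituted for a parameter in a smooth family. Indeed, the resulting lifts preserve $\mu$ and have unchanged differential on $\ker d\mu$, so they are still $\mu$-maps.

First we show how to glue. Let $p$ be a smooth function, and put

$$
X_1=X\cap\{p\le c\},\qquad X_2=X\cap\{p\ge c\}.
$$

Assume that $h$ has smoothings $G_1,G_2$ near $X_1,X_2$, and that all families have smoothings near $X_1\cap X_2$. Following $G_1$ backwards and then $G_2$ gives a family on $B\times[0,1]$. After reparametrization it is smooth near the boundary. Choose a smoothing of it near $X_1\cap X_2$.

For $\sigma\in[0,1]$, define $G^\sigma$ by moving along the concatenated path from $h$ to the point $\sigma$, and then along this new smoothing. Each $G^\sigma$ is a smoothing of $h$ whose end depends smoothly on $\sigma$. For $\sigma=0,1$ we get $G_1,G_2$, followed by a stationary homotopy. Now substitute $\sigma=\chi(p)$, where $\chi$ passes from $0$ to $1$ in a small interval around $c$. This gives a smoothing near $X$. Up to that reparametrization, it differs from $G_1,G_2$ only near $p=c$.

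Choose smooth functions $p_1,\dots,p_l$ which embed $P$ in $\mathbb R^l$, with $p_1$ proper. We claim that all families have smoothings near the preimage of any compact box. We use induction on the dimension of the box, starting with Lemma 6.2. Suppose some family has no smoothing near a box, and bisect the box across a longest edge. By gluing and induction, the family has no smoothing near one of the halves. Repeating this, we obtain boxes shrinking to a point, which contradicts Lemma 6.2.

Finally, smooth near each of the compact sets $\{i\le p_1\le i+1\}$, $i\in\mathbb Z$, and glue. The cases $j=0$ and $j=1$ give the theorem. ∎

## 7. The obstruction class

Let $M$ be tall, with $Q\cong P\times\Sigma$. By Proposition 5.2, $Z$ acts on all of $M$ by Hamiltonian automorphisms. Let $\Lambda^\vee\subseteq\operatorname{Lie}A$ be the lattice dual to $\Lambda$.

**7.1. Proposition.** *There is an exact sequence*

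$$
0\to H^1(\Sigma,\pi_0(Z))\to H^1(Q,\mathcal A)\xrightarrow{\ c\ }\Lambda^\vee\cap\operatorname{Lie}Z\to0 .
$$

*The kernel of $c$ consists of the classes of locally constant $Z$-valued cocycles on $\Sigma$.*

*Proof:* In this proof all coefficient groups are discrete. The simple roots $\alpha$ are linearly independent. So Theorem 2.1 iii) and Proposition 5.2 ii) give a commutative diagram of sheaves on $P\times\Sigma$ with exact rows:

$$
\begin{matrix}
0\to&Z&\to&A&\to&\bigoplus_\alpha\mathbb R/\mathbb Z&\to0\\
&\downarrow&&\|&&\downarrow\\
0\to&\mathcal Z&\to&A&\to&\bigoplus_\alpha(\mathbb R/\mathbb Z)_{P_\alpha\times\Sigma}&\to0
\end{matrix}
$$

Since $P$ and the $P_\alpha$ are convex and non-empty, the right vertical arrow is an isomorphism on cohomology. Hence $H^i(Q,\mathcal Z)=H^i(\Sigma,Z)$. In the same way, $H^i(Q,\mathfrak z)=H^i(\Sigma,\operatorname{Lie}Z)$. As $\mathcal V$ is fine, Proposition 5.2 iii) yields the exact sequence

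$$
H^1(\Sigma,\operatorname{Lie}Z)\to H^1(\Sigma,Z)\to H^1(Q,\mathcal A)\xrightarrow{\ c\ }\operatorname{Lie}Z\xrightarrow{\ \exp(-\,\cdot\,)\ }Z .
$$

The first map has cokernel $H^1(\Sigma,\pi_0(Z))$, because $H_1(\Sigma,\mathbb Z)$ is free. ∎

Let $M'$ be a second tall manifold with the same pair, and let $h:Q\to Q'$ be an isomorphism. Choose a smooth isomorphism isotopic to $h$. Its local lifts form a torsor under $\mathcal A$, whose class we denote by $o(h)\in H^1(Q,\mathcal A)$.

**7.2. Proposition.** *i) The class $o(h)$ depends only on the isotopy class of $h$. It is additive under composition.*

*ii) At every regular value, the slope of $a'-a$ is $\pm c(o(h))$, with a universal sign.*

*iii) If $o(h)=0$, then $a'-a$ is constant. If this constant is zero, then $h$ is isotopic to the map induced by an isomorphism $M\to M'$ of Hamiltonian manifolds.*

*Proof:* i) By Theorem 6.1, two choices are joined by a smooth family $h_t$. Its local lifts define time dependent invariant vector fields on $M'$, tangent to the fibers of $\mu$ and unique up to sections of $\mathcal V$. Patch them by a partition of unity. The resulting flow is complete because $\psi$ is proper, and it lifts $h_th_0^{-1}$ globally. So $o(h_0)=o(h_1)$. Additivity is clear, since $\mu$-maps commute with $A$.

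ii) Let $\eta$ be a regular value. Then $\mu^{-1}(\eta)\to Q_\eta$ is an orbifold principal $A$-bundle. By [DH], the slope of $a$ at $\eta$ is its real Chern class, evaluated on $Q_\eta$.

Choose local lifts $\varphi_i$ whose transition maps have the form $z_{ij}\exp v_{ij}$, with $z_{ij}$ constant. On $\mu^{-1}(\eta)$ the $v_{ij}$ are smooth functions with values in $\operatorname{Lie}A$. For connection forms $\vartheta,\vartheta'$ put $\vartheta_i=\varphi_i^*\vartheta'-\vartheta$. Then $\vartheta_j-\vartheta_i=dv_{ij}$, and the forms $d\vartheta_i$ glue to the difference of the curvatures. By the Čech–de Rham isomorphism, this difference represents, up to sign, the class of $v_{ij}+v_{jk}+v_{ki}$. That class is $c(o(h))$ by the definition of the connecting homomorphism.

iii) We may assume that $h$ lifts to a global $\mu$-map $\varphi$. The form $\beta=\varphi^*\omega'-\omega$ is closed and basic, because both terms have the moment map $\mu$. Basic forms compute $H^*(Q,\mathbb R)$ [Ko], and $H^2(Q,\mathbb R)=\mathbb R$ by integration over any regular fiber. Therefore $a'(\eta)-a(\eta)=\int_{Q_\eta}\beta$ is constant. If it is zero, then $\beta=d\beta_1$ with $\beta_1$ basic.

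We claim that $\omega_t=\omega+t\beta$ is non-degenerate for $0\le t\le1$. Fix a point $x$ with data $(H,S)$ and let $2n=\dim M$. The kernel of $\beta_x$ contains the tangent space of the orbit. Hence $\omega_t^n/\omega^n$ at $x$ equals the corresponding ratio of top powers on $S$. Differentiating $\iota_\zeta\beta=0$ at $x$, for $\zeta\in\mathfrak h$, shows that the kernel also contains $S_1$. So the ratio can be computed on $S_0$. Since $\dim_{\mathbb R}S_0\le2$, it is an affine function of $t$. It is positive for $t=0$, and for $t=1$ because $\varphi$ preserves the orientation. This proves the claim.

The vector field defined by $\iota_{v_t}\omega_t=-\beta_1$ is invariant. It annihilates $\mu$ because $\beta_1$ is basic, so it is complete. Its flow consists of $\mu$-maps and pulls $\omega_t$ back to $\omega$. Composing $\varphi$ with the time one map gives the required isomorphism. ∎

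Given a locally constant $Z$-valued cocycle on an open cover $(V_i)$ of $\Sigma$, we can reglue the parts of $M$ over $P\times V_i$ by it. We call the result a *twist* of $M$. It is a tall manifold with the same labelled orbit space and the same area function. The obstruction class of the identity is the class of the cocycle. Propositions 7.1 and 7.2 now give:

**7.3. Corollary.** *Let $h:Q\to Q'$ be an isomorphism. If $a$ and $a'$ have the same slope at one regular value, then $a'-a$ is constant, and there is a unique class in $H^1(\Sigma,\pi_0(Z))$ such that $o(h)$ vanishes after twisting $M$ by it. If moreover $a=a'$, this twist is isomorphic to $M'$ by a map which induces $h$ up to isotopy.*

## 8. The classification

We first solve the existence problem locally.

**8.1. Lemma.** *Let $(P,\Lambda)$ be a multiplicity free pair, and let $Y_1,\dots,Y_k$ be models of exceptional types over $\xi$. Let $a_0>0$, and let $\gamma\in\operatorname{Lie}Z_\xi$ satisfy $\exp\gamma=m_1\cdots m_k$. Then, for every $\Sigma$, there is a tall manifold over a neighborhood $U$ of $\xi$ with lattice $\Lambda$, with surface $\Sigma$, with these exceptional types over $\xi$, and with area function*

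$$
a(\xi+\lambda)=a_0+\langle\lambda,\gamma\rangle-\sum_i\nu_i(\lambda).
$$

*Proof:* Take $\xi=0$ and $U$ so small that $Z_U=Z_\xi$. This group acts on $F_U$ by Hamiltonian automorphisms. The restriction of $\psi$ to $\operatorname{Lie}Z_\xi$ is a moment map for this action on a dense open set. By continuity it is a smooth moment map everywhere.

Choose $\epsilon>0$ with $k\epsilon<a_0$, and a small open interval $I$ around $\epsilon$. Shrink $U$ so that $\nu_i<\inf I$ on $U$. Consider

$$
(F_U\times I\times\mathbb R)/\!\sim\ ,\qquad (y,\rho,t+1)\sim(m_iy,\rho,t),\tag{8.1}
$$

with the form $\omega_F+d\rho\wedge dt$. It is a convex multiplicity free $K\times S^1$-manifold, where the circle has Hamiltonian $d_i\rho$. The part of $Y_i$ with $\psi\in U$ and $\rho\in I$ has the same momentum image, and by (5.2) it has the same lattice. By Theorem 2.1 i), the two are isomorphic.

Remove $k$ open discs from $\Sigma$, and call the result $\Sigma^\circ$. Give the $i$-th boundary collar coordinates $\rho\ge\epsilon$ and $t\in\mathbb R/\mathbb Z$, with $d\rho\wedge dt$ positive. There is a principal $Z_\xi$-bundle $\Pi$ on $\Sigma^\circ$ with a connection $\vartheta$ such that:

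- $\vartheta$ is flat on the collars, with holonomy $m_i$ in the direction of $t$;
- $\int_{\Sigma^\circ}d\vartheta=\gamma$.

Indeed, take a flat bundle with these holonomies outside one further disc. By Stokes' formula, the condition $\exp\gamma=m_1\cdots m_k$ allows us to extend it over that disc with total curvature $\gamma$.

Choose an area form $\sigma$ on $\Sigma^\circ$, of total area $a_0-k\epsilon$, which equals $d\rho\wedge dt$ on thin collars. The minimal coupling form

$$
\sigma+\omega_F+d\langle\psi,\vartheta\rangle
$$

descends to $\Pi\times^{Z_\xi}F_U$, and the moment map of $F_U$ is a moment map for it. It is non-degenerate where $\psi=0$, hence everywhere after shrinking $U$. Its reduction at $\lambda$ has area $a_0-k\epsilon+\langle\lambda,\gamma\rangle$.

Over the collars, this manifold is of the form (8.1). So we can glue in the parts $\{\psi\in U,\ \rho\le\epsilon\}$ of the $Y_i$. By (3.1), each of them adds $\epsilon-\nu_i(\lambda)$ to the area. ∎

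**8.2. Lemma.** *The area function of a tall manifold extends to an admissible function on $P$.*

*Proof:* Fix $\xi$, and use the notation of Lemma 4.3 with $Z_U=Z_\xi$. Over $Q_\xi\setminus\{x_1,\dots,x_k\}$, the local lifts of $(\psi,q)$ to $\mu$-maps into $F_U\times\Sigma$ form a torsor under $\mathcal A$. By Proposition 5.2, dividing by $\exp\mathcal V$ gives a principal covering with group $\pi_0(Z_\xi)$.

We compute its monodromy around $x_i$. Let $R_t$ be the flow of $\rho$ on $Y_i$, and let $R'_t$ rotate the second factor of $F_U\times D_i$ by $e^{2\pi it}$. If $\varphi$ is a local lift, then $R_t'\varphi R_t^{-1}$ is a smooth family of local lifts which travels once around $x_i$ and ends at $\varphi m_i^{-1}$. The small loops around the $x_i$ add up to zero in homology. Hence $m_1\cdots m_k$ lies in the identity component of $Z_\xi$.

So there is $\gamma$ as in Lemma 8.1. Let $M'$ be the manifold constructed there. By Lemma 4.4, its orbit space is isomorphic to $Q$ near $\xi$. By Propositions 7.1 and 7.2 ii), the slope of $a-a'$ is one and the same element of $\Lambda^\vee\cap\operatorname{Lie}Z_\xi$ at all regular values near $\xi$. Add this element to $\gamma$. This does not change $\exp\gamma$, and it makes the slopes equal. By Corollary 7.3, $a-a'$ is then constant near $\xi$. This gives (1.1) and the continuous extension.

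Finally, $a(\xi)>0$, because near $\xi$ the function $a$ is bounded below by the area of $D$ in a product chart $F_U\times D$. ∎

*Proof of Theorem 1.1:* We allow $P$ to be non-compact. Part i) follows from section 4 and Lemma 8.2.

For ii), let $(M,h)$ and $(M',h')$ be marked manifolds with area function $a$. By Propositions 7.1 and 7.2, the class $o(h'^{-1}h)$ lies in $H^1(\Sigma,\pi_0(Z))$, it is additive, and it vanishes exactly when the marked manifolds are isomorphic. Every class is realized by a twist. It remains to prove that one manifold exists.

Let $X\subseteq P$ be compact and convex. A *solution near $X$* is a tall manifold over a convex open neighborhood $U$ of $X$, with area function $a$, together with an isomorphism of its orbit space onto the part of the painting over $U$. By Lemmas 8.1 and 4.4, there is a solution near every point.

Let a hyperplane cut $X$ into two closed halves $X_1,X_2$, and let $(M_i,h_i)$ be solutions over $U_i\supseteq X_i$. Over the convex set $U_1\cap U_2$, they differ by a class in $H^1(\Sigma,\pi_0(Z_{U_1\cap U_2}))$. By (2.1) and the freeness of $H_1(\Sigma,\mathbb Z)$, this class comes from $H^1(\Sigma,\pi_0(Z_{U_1}))$. After twisting $M_1$, Corollary 7.3 gives an isomorphism $\varphi:M_1\to M_2$ over $U_1\cap U_2$ such that $h_2\varphi$ is isotopic to $h_1$.

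Cut off this isotopy by a function on $P$, and change $h_1$ accordingly. Then $h_2\varphi=h_1$ near $X_1\cap X_2$. After shrinking $U_1$ and $U_2$, the two manifolds glue along $\varphi$ to a solution near $X$. Repeated bisection, as in section 6, now shows that there is a solution near every compact convex $X$. This settles the case of compact $P$.

In general, exhaust $P$ by compact convex sets $X_j$, each contained in the interior of the next. By the argument just given, a solution near $X_{j+1}$ can be twisted and remarked so that it extends a given solution near $X_j$. The union of these solutions is the required manifold. ∎

The theorem also applies to a dense part of every compact manifold of complexity one.

**8.3. Proposition.** *Let $M$ be compact of complexity one, and let $P^{\rm t}$ be the set of $\xi\in P$ for which $Q_\xi$ is not a point. Then $P^{\rm t}$ is open in $P$, convex, and contains $P^0$. Thus $M_{P^{\rm t}}$ is a tall manifold which is dense in $M$.*

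*Proof:* Openness follows from Lemma 3.1. Over $P^0$, the group $H$ acts on $S\ne0$ through a subgroup of $A$ whose moment map is surjective. So the weights satisfy a positive linear relation, and there is a non-constant invariant. Hence $P^0\subseteq P^{\rm t}$.

By (1.1), the function $a$ is continuous and positive on $P^{\rm t}$, and concave on $P^0$. Let $\xi\in P\setminus P^{\rm t}$ and $\eta\in P^0$. Over a neighborhood of $\xi$, the manifold $M$ is part of a single model, so the maps $\delta_t$ show that $a(\xi+t(\eta-\xi))\to0$ as $t\to0$. If $\xi$ lay between two points of $P^{\rm t}$, concavity would bound these values away from zero. ∎

**Example:** Let $K=SO(n)$, $n\ge3$, and let $F$ be the smooth quadric in $\mathbb P(\mathbb C^n\oplus\mathbb C)$. Then $P=[0,b]$ and $\Lambda=\mathbb Z$, in units of the highest weight of $\mathbb C^n$. The fiber over $0$ is a Lagrangian sphere $S^{n-1}$. We have $Z=Z_0=\{\pm1\}$, where $-1$ acts on this sphere by the antipodal map.

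The model $Y=\mathbb C^n$ is an exceptional type over $0$, with

$$
f=\textstyle\sum z_i^2,\qquad \nu(\lambda)=\lambda/2,\qquad m=-1,\qquad E_Y=\{0\}.
$$

Let $E$ consist of $k$ points of this type. Since $\operatorname{Lie}Z_0=0$, Theorem 1.1 shows that a manifold with this painting exists if and only if $k$ is even. Its area function must be $a(\lambda)=a_0-k\lambda/2$, and exactly the values $a_0>kb/2$ occur. For $\Sigma=S^2$ these data determine the manifold.

Now let $k=0$ and let $\Sigma$ have positive genus. A non-trivial twist of $F\times\Sigma$ has the same painting and the same area function as $F\times\Sigma$. But the two are not isomorphic: the $SO(n-1)$-fixed points in $\mu^{-1}(0)$ form a double cover of $\Sigma$, which is connected for the twist and disconnected for the product. So the finite invariant cannot be omitted.
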